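\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{Remark}[Theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\ve}{\epsilon}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\TT}{{\mathbb{T}^3}}
\newcommand{\BS}{{\mathbb{S}^2}}
\newcommand{\BA}{\mathbb{A}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\CE}{\mathcal{E}}
\newcommand{\CH}{\mathcal{H}}
\newcommand{\CL}{\mathcal{L}}
\newcommand{\CM}{\mathcal{M}}
\newcommand{\CY}{\mathcal{Y}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\p}{\partial}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Small Deborah number limit in three dimensions]{The small Deborah number limit of the Doi--Onsager equation with hydrodynamics in three dimensions}
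\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We justify the small Deborah number limit of the Doi--Onsager equation coupled to the Navier--Stokes equations on the three-dimensional torus, globally in time and for arbitrary data of bounded energy. The molecular interaction has finite range and may couple positions with orientations. Weak solutions exist, and a subsequence converges to a weak solution of the full Ericksen--Leslie system, with an Oseen--Frank energy whose elastic constants need not be equal. The elastic force is obtained in the form $-(\nabla n)^Th$, where $h$ is the molecular field, and no defect measure appears. The proof rests on a small-energy regularity theorem that uses no monotonicity formula, and on divergence-free test functions that avoid the moving filaments where the energy concentrates.
\end{abstract}

\maketitle

\section{Introduction}

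\subsection{Molecular and continuum theories of nematic flow}
A nematic liquid crystal is a fluid of elongated molecules whose axes are locally aligned while their centers remain disordered. The molecular theory of Onsager and Doi \cite{DE} describes it by a probability density $f(x,m,t)$ of orientations $m\in\BS$ at each point. The continuum theory of Ericksen and Leslie retains only the mean axis $n(x,t)$. This paper derives the second theory from the first in three dimensions, without stopping at singularities.

We work on $\TT=\RR^3/\mathbb Z^3$, and convolutions are taken over $\RR^3$. The Deborah number is $\ve$ and the interaction range is $\ell=\sqrt\ve$. For any kernel $G$ we put $G_\ve(z)=\ell^{-3}G(z/\ell)$. Two molecules with separation $z$ and orientations $m,m'$ interact through the potential
\[
-Y(m)\cdot K_\ve(z)Y(m').
\]
Here $Y$ is a smooth even map from $\BS$ into a finite-dimensional Euclidean space $\CY$. Its components and the constant $1$ are linearly independent, and $Y(Rm)=\varpi(R)Y(m)$ for an orthogonal representation $\varpi$ of $SO(3)$. The kernel $K\in C_c^\infty(B_1)$ takes values in the symmetric operators on $\CY$, and
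\[
K(-z)=K(z),\qquad K(Rz)=\varpi(R)K(z)\varpi(R)^T,\qquad \int K=I .
\]
The choice $Y=\sqrt\alpha\,(m\otimes m-\frac13I)$, $K=k(|z|)I$ gives the Maier--Saupe potential $\alpha k_\ve|m\wedge m'|^2$, up to a term independent of $m,m'$.

Write $\langle\,\cdot\,\rangle_f=\int_\BS(\cdot)f\,dm$ and
\[
Q=Q[f]=\langle Y\rangle_f,\qquad u=K_\ve*Q,\qquad \mu=\log f-u\cdot Y .
\]
Let $\kappa_{ij}=\p_jv_i$ be the velocity gradient, with symmetric part $D$ and antisymmetric part $\Omega$. The Doi--Onsager system \cite{EZ,WZZ} is
\begin{align}
&\p_tf+v\cdot\nabla f+\dv_m\big(f(\kappa m)^\top\big)=\tfrac1\ve\dv_m(f\nabla_m\mu),\label{DOf}\\
&\p_tv+v\cdot\nabla v+\nabla p=\eta_s\Delta v+\dv\sigma+F,\qquad\dv v=0,\label{DOv}\\
&\sigma=\eta_r\langle(m\cdot Dm)\,m\otimes m\rangle_f+\tfrac1\ve\langle\nabla_m\mu\otimes m\rangle_f,\qquad F_i=-\tfrac1\ve\langle\p_i\mu\rangle_f=\tfrac1\ve Q\cdot\p_iu.\nonumber
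\end{align}
The viscosities satisfy $\eta_s>0$ and $\eta_r\ge0$. The symbol $\top$ denotes the part tangent to $\BS$, and $(\dv\sigma)_i=\p_j\sigma_{ij}$.

The continuum theory is built on the Oseen--Frank density
\begin{equation}\label{OF}
\begin{split}
E_{OF}={}&\tfrac{k_1}2(\dv n)^2+\tfrac{k_2}2(n\cdot\operatorname{curl}n)^2+\tfrac{k_3}2|n\wedge\operatorname{curl}n|^2\\
&+\tfrac{k_2+k_4}2\big(\tr(\nabla n)^2-(\dv n)^2\big).
\end{split}
\end{equation}
The molecular field $h$ is the part of $-\frac{\delta}{\delta n}\int E_{OF}$ orthogonal to $n$. With $N=\p_tn+v\cdot\nabla n-\Omega n$, the Ericksen--Leslie system reads
\begin{align}
&\gamma_1N+\gamma_2\big(Dn-(n\cdot Dn)n\big)=h,\label{ELn}\\
&\p_tv+v\cdot\nabla v+\nabla p=\eta_s\Delta v+\dv\sigma^L-(\nabla n)^Th,\qquad\dv v=0,\label{ELv}
\end{align}
where $((\nabla n)^Th)_i=h\cdot\p_in$ and
\[
\sigma^L=\alpha_1(n\cdot Dn)\,n\otimes n+\alpha_2N\otimes n+\alpha_3n\otimes N+\alpha_4D+\alpha_5Dn\otimes n+\alpha_6n\otimes Dn .
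\]

\subsection{From the molecular theory to the continuum theory}
The passage from \eqref{DOf}--\eqref{DOv} to \eqref{ELn}--\eqref{ELv} was carried out formally by Kuzuu and Doi \cite{KD} and by E and Zhang \cite{EZ}. Wang, Zhang and Zhang \cite{WZZ} justified it for the Maier--Saupe potential by a Hilbert expansion, which requires a smooth limit. Liu and Wang \cite{LW} posed the problem in the framework of weak solutions and solved it without the fluid, obtaining the harmonic map heat flow. They pointed to the lack of a monotonicity formula and of a maximum principle as the obstacles in the coupled case. In both papers the limit energy is a multiple of $|\nabla n|^2$.

Unequal elastic constants arise when $K$ is not scalar. In the static case Taylor \cite{T} proved $\Gamma$-convergence for such kernels. Canevari and Taylor \cite{CT} then proved small-energy regularity for minimizers, following the work of Contreras and Lamy \cite{CL} on local energies. Minimality is not available for the time slices of a flow.

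With a fluid, the main difficulty is that the elastic force is a product of two weakly convergent sequences. For local relaxations of the constraint $|n|=1$ this was overcome in two dimensions, see Kortum \cite{K} and Xin and Zhang \cite{XZ}. In three dimensions, for the simplified one-constant system, it was overcome by Lin and Wang \cite{LinW} for directors in a hemisphere and by Kortum and Wang \cite{KW} under axial symmetry. For general data and Frank constants, Lasarzik \cite{Las} obtained measure-valued and dissipative solutions.

\subsection{Main results}
The homogeneous free energy is $\CE_0[f]=\int_\BS f\log f-\frac12|Q[f]|^2$, and $E_0$ denotes its minimum over probability densities. For $A\in\CY$ set
\[
Z(A)=\int_\BS e^{A\cdot Y},\qquad M_A=e^{A\cdot Y}/Z(A),\qquad\Gamma(A)=Q[M_A]=\nabla\log Z(A).
\]
We make two hypotheses.
\begin{itemize}
\item[(H1)] The minimizers of $\CE_0$ are the rotations $f_n$, $n\in\BS$, of one nonconstant density, where $f_n$ depends only on $(m\cdot n)^2$. At $Q_n=Q[f_n]$, the kernel of $I-D\Gamma$ is the tangent plane of $\CM=\{Q_n:n\in\BS\}$.
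\item[(H2)] The symbol $a(\xi)=I-\int K(z)e^{-iz\cdot\xi}dz$ satisfies, for some $c>0$,
\[
a(\xi)\ge c\min(|\xi|^2,1),\qquad 3a(\xi)-\xi\cdot\nabla a(\xi)\ge c\min(|\xi|^2,1).
\]
\end{itemize}
Hypothesis (H1) describes a nondegenerate uniaxial phase. The last inequality in (H2) is Derrick's condition that elastic energy increases under dilation. Both hypotheses hold for the Maier--Saupe potential with $\alpha>7.5$ and any $k\ge0$, and for kernels that produce three different Frank constants (Section \ref{sec:ex}).

Let $\CL_\ve w=(w-K_\ve*w)/\ve$, and define
\begin{gather*}
\CE_\ve[f,v]=\int_\TT\Big(\tfrac12|v|^2+\tfrac1\ve(\CE_0[f]-E_0)+\tfrac12Q\cdot\CL_\ve Q\Big)dx,\\
g=\tfrac1\ve\sqrt f\,\nabla_m\mu=\tfrac1\ve\big(2\nabla_m\sqrt f-\sqrt f\,\nabla_m(u\cdot Y)\big).
\end{gather*}
A \emph{weak solution} of \eqref{DOf}--\eqref{DOv} is a pair with $f\ge0$, $\int_\BS f\,dm=1$, $v\in L^\infty_tL^2_x\cap L^2_{t,loc}H^1_x$ and $g\in L^2$, which satisfies the equations and the initial condition $(f^{in},v^{in})$ in distributions, and for a.e.\ $t$ obeys
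\begin{equation}\label{energy}
\CE_\ve[f,v](t)+\int_0^t\!\!\int_\TT\Big(\eta_s|\nabla v|^2+\eta_r\langle(m\cdot Dm)^2\rangle_f+\int_\BS|g|^2\Big)\le\CE_\ve[f^{in},v^{in}].
\end{equation}

The coefficients of the limit are as follows. Put
\begin{equation}\label{defA}
\BA(\nabla w,\nabla w')=\tfrac12\int K(z)(z\cdot\nabla w)\cdot(z\cdot\nabla w')\,dz,\qquad E_{OF}=\tfrac12\BA(\nabla Q_n,\nabla Q_n).
\end{equation}
This density is quadratic in $\nabla n$, even in $n$ and $O(3)$-invariant, so it has the form \eqref{OF} by Frank's theorem \cite{V}. By (H2), $\BA$ satisfies the Legendre--Hadamard condition, and hence $k_1,k_2,k_3>0$. Let $S_l$ be the $f_n$-average of the $l$-th Legendre polynomial of $m\cdot n$, and let $b\perp n$ be a unit vector. Set
\begin{equation}\label{Leslie}
\begin{gathered}
\gamma_1=\sup_\psi\big\langle2(b\wedge m)\cdot\nabla_m\psi-|\nabla_m\psi|^2\big\rangle_{f_n}>0,\qquad\gamma_2=-S_2,\\
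\alpha_1=(\eta_r-1)S_4,\qquad\alpha_2=\tfrac12(\gamma_2-\gamma_1),\qquad\alpha_3=\tfrac12(\gamma_2+\gamma_1),\\
\alpha_4=\tfrac13(1-S_2)+2(\eta_r-1)\big(\tfrac1{15}-\tfrac2{21}S_2+\tfrac1{35}S_4\big),\\
\alpha_6=\tfrac27(\eta_r-1)(S_2-S_4),\qquad\alpha_5=\alpha_6+S_2 .
\end{gathered}
\end{equation}
For the Maier--Saupe potential and $\eta_r=\frac12$ these are the coefficients in \cite{WZZ}.

A line field on $\TT$ need not be orientable, so we allow directors that are periodic up to sign. A \emph{weak solution} of \eqref{ELn}--\eqref{ELv} consists of a divergence-free $v\in L^\infty_tL^2_x\cap L^2_{t,loc}H^1_x$ and a unit field $n\in L^\infty_tH^1_x\cap C_tL^2_x$, with $N,h\in L^2_{t,loc}L^2_x$, such that the following hold. First, $h\cdot n=0$ and, for a.e.\ $t$ and all $\Theta\in C^\infty(\TT;\RR^3)$,
\begin{equation}\label{weakh}
\int_\TT h\cdot(\Theta\wedge n)=-\int_\TT\Big(\frac{\p E_{OF}}{\p\nabla n}:\nabla(\Theta\wedge n)+\frac{\p E_{OF}}{\p n}\cdot(\Theta\wedge n)\Big).
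\end{equation}
Second, \eqref{ELn} holds a.e. Third, \eqref{ELv} and its initial condition hold against smooth divergence-free test fields.

\begin{Theorem}\label{main}
Assume {\rm(H1)} and {\rm(H2)}.

{\rm(i)} For every $\ve>0$, every family of probability densities $f^{in}(x,\cdot)$ and every divergence-free $v^{in}$ with $\CE_\ve[f^{in},v^{in}]<\infty$, the system \eqref{DOf}--\eqref{DOv} has a global weak solution.

{\rm(ii)} Let $(f_\ve,v_\ve)$, $\ve\to0$, be any global weak solutions with $\sup_\ve\CE_\ve[f^{in}_\ve,v^{in}_\ve]<\infty$. Along a subsequence, for every $T>0$,
\[
v_\ve\to v\ \text{ in }L^2(\TT\times(0,T)),\qquad f_\ve\to f_n\ \text{ in }L^\infty(0,T;L^1(\TT\times\BS)),
\]
where $(v,n)$ is a global weak solution of \eqref{ELn}--\eqref{ELv} with the coefficients \eqref{defA}, \eqref{Leslie}. Its initial data are given by $v_\ve^{in}\rightharpoonup v^{in}$ and $Q[f^{in}_\ve]\to Q_{n(0)}$ in $L^2$. For a.e.\ $t$,
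\begin{multline}\label{ELenergy}
\int_\TT\big(\tfrac12|v|^2+E_{OF}\big)(t)+\int_0^t\!\!\int_\TT\Big(\eta_s|\nabla v|^2+\alpha_1(n\cdot Dn)^2+\alpha_4|D|^2+(\alpha_5+\alpha_6)|Dn|^2\\
+2\gamma_2N\cdot Dn+\gamma_1|N|^2\Big)\le\liminf_{\ve\to0}\CE_\ve[f^{in}_\ve,v^{in}_\ve],
\end{multline}
and $n(t)\in H^2_{loc}$ outside a closed set $\Sigma_t\subset\TT$ with $\CH^1(\Sigma_t)<\infty$.
\end{Theorem}

\begin{Remark}
Any divergence-free $v^{in}\in L^2$ and any $n^{in}\in H^1(\TT;\BS)$ can be prescribed, by taking $f^{in}_\ve=f_{n^{in}}$. By Plancherel's theorem, the right side of \eqref{ELenergy} is then the energy of $(v^{in},n^{in})$.
\end{Remark}

\begin{Remark}
The elastic force in \eqref{ELv} is the integrable function $-(\nabla n)^Th$, as in the weak formulation of \cite{EL}. Where $n\in H^2$, it differs by a gradient from the divergence of the Ericksen stress $-(\nabla n)^T\p E_{OF}/\p\nabla n$. The two forms therefore agree outside $\Sigma_t$. We do not claim that they agree across $\Sigma_t$, which is a stationarity property of $n(t)$. Even for harmonic maps, stationarity can be lost under weak limits \cite{DLL}.
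\end{Remark}

We now outline the proof of (ii). The dissipation shows that $H=(Q-\Gamma(u))/\ve$ is bounded in $L^2$. Thus at most times $u$ solves a nonlocal elliptic system with an $L^2$ error. Modulo gradients $F_i=H\cdot\p_iu$, and both factors converge only weakly.

The first step is a small-energy regularity theorem for this system (Theorem \ref{thm:reg}). We take a counterexample at the smallest possible scale and divide its energy by its size. The limit is a network of curves in mechanical equilibrium, and the choice of scale forces it to have the least possible density. Before the limit such a curve must have gaps. Next to a gap, equilibrium doubles the density, and this contradicts the one-sided maximal inequality.

The second step is to show that concentrations exert no force (Proposition \ref{prop:force}). The underlying fact is that a curve has zero capacity, so that a thin filament exerts no drag on a viscous fluid \cite{Lac,HPS}. Our filaments have no common thickness and no bound on their speed. We therefore split $\nabla u$ into frequency bands. Each band is carried by a thin set that stays in place much longer than the parabolic time of its scale, which leaves room for a logarithmic cut-off. We keep the cut-off solenoidal by pulling test fields back under Federer--Fleming deformations.

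Section 2 treats the mean-field energy. Sections 3 and 4 study the elliptic system. Section 5 proves (i) and the uniform estimates, Section 6 constructs the director, and Section 7 deals with the force. Section 8 identifies the Leslie stress and concludes.

\section{The mean-field energy}

\subsection{Admissible interaction kernels}\label{sec:ex}
\begin{Lemma}
Let $Y=\sqrt\alpha\,(m\otimes m-\frac13I)$ with $\alpha>7.5$, and let $K=kI$ with $k\in C_c^\infty(B_1)$ radial, nonnegative and of integral one. Then {\rm(H1)} and {\rm(H2)} hold.
\end{Lemma}
\begin{proof}
The minimizers are proportional to $e^{\eta(m\cdot n)^2}$ with $\eta=\eta(\alpha)>0$; see \cite{FS,LZZ} and \cite[Lemma 2.2]{LW}. By \cite[Theorem 4.6]{WZZ}, a function $\phi$ of mean zero makes $\phi/f_n-Q[\phi]\cdot Y$ constant exactly when it is an infinitesimal rotation of $f_n$. If $D\Gamma(Q_n)B=B$, then $\phi=f_nB\cdot(Y-Q_n)$ is such a function and $B=Q[\phi]$, so $B$ is tangent to $\CM$. The converse follows by differentiating $\Gamma(Q_n)=Q_n$.

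Next, $a(\xi)=\int k(z)\,\omega(|z||\xi|)\,dz$ with $\omega(s)=1-\frac{\sin s}s\ge c\min(s^2,1)$. We have $2\omega-s\omega'=2+\cos s-3\frac{\sin s}s\ge0$, because $s-\frac{3\sin s}{2+\cos s}$ has derivative $\big(\frac{1-\cos s}{2+\cos s}\big)^2$. Hence $3a-\xi\cdot\nabla a\ge a\ge c\min(|\xi|^2,1)$.
\end{proof}

\begin{Remark}
Append to this $Y$ a small multiple of the traceless part of $m^{\otimes4}$. By the implicit function theorem on the normal slices of $\CM$, (H1) persists. Hypothesis (H2) persists when a small term $A_{ij}\p_i\p_jk$ is added to $kI$. Let $A_{ij}\xi_i\xi_j$ be the squared norm of the contraction of $\xi$ with the second-order component of $Q$, or with the fourth-order one. Evaluating on $\nabla n=e_1\otimes e_i$ at $n=e_3$, one finds that $(k_1,k_2,k_3)$ changes by a nonzero multiple of $(1,0,1)$, or of $(23,3,30)$. So the ratios $k_1:k_2:k_3$ covered by Theorem \ref{main} contain an open set. The theorem itself assumes no smallness of the anisotropy.
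\end{Remark}

\subsection{The homogeneous energy near its minimizers}
Set $d(A)=\dist(A,\CM)$ and
\[
W(A)=\tfrac12|A|^2-\log Z(A)-E_0,\qquad V(A)=W(A)-\tfrac12|A-\Gamma(A)|^2 .
\]
For every probability density $f$ and every $A\in\CY$, expansion gives
\begin{equation}\label{entropy}
\CE_0[f]-E_0=\int_\BS f\log\frac f{M_A}+W(A)-\tfrac12|Q[f]-A|^2 .
\end{equation}
For $b\in\RR^3$, let $J_b$ be the antisymmetric operator on $\CY$ with $(b\wedge m)\cdot\nabla_mY=J_bY$.

\begin{Lemma}\label{lem:bulk}
We have $f_n=M_{Q_n}$, and $n\otimes n\mapsto Q_n$ is a diffeomorphism onto $\CM$. Moreover
\[
\nabla V=D\Gamma\,(A-\Gamma),\qquad\Gamma(A)\cdot J_bA=0 .
\]
On bounded sets $cd^2\le V\le W\le Cd^2$ and $(I-D\Gamma)D\Gamma\ge-Cd$. Near $\CM$, $|A-\Gamma(A)|\ge cd$.
\end{Lemma}
\begin{proof}
Taking $f=M_A$ in \eqref{entropy} gives $V(A)=\CE_0[M_A]-E_0\ge0$. Taking $f=f_n$ and $A=Q_n$ gives $f_n=M_{Q_n}$ and $W(Q_n)=0$. Since $A\mapsto M_A$ is injective, $V$ and $W$ vanish exactly on $\CM$. A nonconstant density has at most one axis of symmetry, so the equivariant map $n\otimes n\mapsto Q_n$ is injective, and hence an embedding.

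The two identities follow from $\nabla W=A-\Gamma$ and from the rotation invariance of $Z$. On $\CM$ the Hessian $I-D\Gamma$ of $W$ is nonnegative, and it is positive on normal vectors by (H1). The same holds for the Hessian $(I-D\Gamma)D\Gamma$ of $V$, because $D\Gamma$ is a nondegenerate covariance matrix. The inequalities follow by Taylor expansion.
\end{proof}

\section{Basic properties of the nonlocal system}

In Sections 3 and 4, $Q:\TT\to\CY$ is any measurable map with $|Q|\le\max|Y|$, and
\[
u=K_\ve*Q,\qquad P=\Gamma(u),\qquad H=(Q-P)/\ve .
\]
Then $u$ and $P$ are smooth, $|\nabla^iu|\le C_i\ell^{-i}$, $|\nabla P|\le C|\nabla u|$, and
\begin{equation}\label{static}
u=K_\ve*P+\ve K_\ve*H,\qquad\text{that is,}\qquad\CL_\ve P+\tfrac1\ve(u-P)=K_\ve*H .
\end{equation}
We write $d=d(u)$, $\|H\|=\|H\|_{L^2(\TT)}$ and
\[
e=|\nabla u|^2+\frac{d^2}\ve,\qquad\theta(x,r)=\frac1r\int_{B_r(x)}e .
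\]
Constants depend only on $Y$ and $K$. The rescaling $x\mapsto x_0+\rho x$ preserves \eqref{static} and $\theta$. It replaces $\ell$ by $\ell/\rho$ and multiplies $\int|H|^2$ by $\rho$.

With $\delta_z\psi(x)=(\psi(x+\ell z)-\psi(x))/\ell$ we have $\int\CL_\ve P\cdot\psi=\frac12\iint K(z)\delta_zP\cdot\delta_z\psi\,dz\,dx$. As $\ve\to0$, this bilinear form converges to the integral of $\BA$, provided one argument converges weakly in $H^1$ and the other strongly. Since $(u-P)\cdot J_bP=0$ by Lemma \ref{lem:bulk}, every scalar test function $\varphi$ satisfies
\begin{equation}\label{rot}
\tfrac12\iint K(z)\,\delta_zP\cdot\delta_z(\varphi J_bP)\,dz\,dx=\int\varphi\,(K_\ve*H)\cdot J_bP .
\end{equation}

\subsection{The stress tensor}
Write $K[y]=Ky\cdot y$. Define $T=\ve^{-1}V(u)I+T'[P]$, where
\[
T'_{ij}[P](x)=\frac{\delta_{ij}}2\int K(z)[\delta_zP(x)]\,dz+\frac14\int_0^1\!\!\int z_j\,\p_iK(z)[\delta_zP(x-s\ell z)]\,dz\,ds .
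\]
By Jensen's inequality, $|T'[P](x)|$ is bounded by a constant times a fixed average of $|\nabla P|^2$ over $B_\ell(x)$.

\begin{Lemma}\label{lem:stress}
We have $\p_jT_{ij}=(K_\ve*H)\cdot\p_iP$. Let $r\ge10\ell$, and let $P'\in H^1_{loc}(\RR^3)$ be constant near infinity and equal to $P$ on $B_r$. Then
\begin{equation}\label{garding}
c\int_{B_r}e\le\int_{B_r}\tr T+C\int_{||x|-r|<2\ell}e+C\int_{|x|>r}|\nabla P'|^2+C\ve\int_{B_r}|H|^2 .
\end{equation}
\end{Lemma}
\begin{proof}
Test \eqref{static} with $X\cdot\nabla P$, where $X$ is a compactly supported vector field. We have $(u-P)\cdot\p_iP=\p_iV(u)$. After integration by parts, $\int\CL_\ve P\cdot(X\cdot\nabla P)$ equals
\[
-\frac1{4\ve}\iint\Big((\dv X(x)+\dv X(y))K_\ve+(X(x)-X(y))\cdot\nabla(K_\ve)\Big)(x-y)\,[P(x)-P(y)] .
\]
Writing $X(x)-X(y)$ as an integral of $\nabla X$ along the segment gives the first claim.

By Plancherel's theorem and (H2),
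\begin{align*}
\int_{\RR^3}\tr T'[P']&=\frac14\iint(6K+z\cdot\nabla K)[\delta_zP']\\
&=\frac1{2\ve}\int(3a-\xi\cdot\nabla a)(\ell\xi)\,\widehat{P'}\cdot\overline{\widehat{P'}}\,\frac{d\xi}{(2\pi)^3}\ge c\int|\nabla K_\ve*P'|^2 .
\end{align*}
On $B_{r-\ell}$ we have $T'[P']=T'[P]$ and $\nabla K_\ve*P'=\nabla u-\ve\nabla K_\ve*H$. The contributions from outside $B_{r-\ell}$ are bounded by the two middle terms on the right of \eqref{garding}. Finally, $V\ge cd^2$.
\end{proof}

The next lemma says that a set of small length carries little energy. Its proof uses the ball growth method of Jerrard \cite{J} and Sandier \cite{S}.

\begin{Lemma}\label{lem:balls}
There is $\beta>0$ with the following property. If $U$ is a finite union of balls whose radii are at least $10\ell$ and add up to $\varrho$, then
\[
\int_Ue\le C\varrho^\beta\Big(\int_\TT e+\|H\|^2\Big).
\]
\end{Lemma}
\begin{proof}
Let $10\ell\le r\le\frac12$, and let $\bar P$ be the mean of $P$ on $\p B_r$. In \eqref{garding} take $P'=\bar P+(P(rx/|x|)-\bar P)(2-|x|/r)_+$ for $|x|>r$. Then $\int_{|x|>r}|\nabla P'|^2\le Cr\int_{\p B_r}e$. The divergence theorem gives
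\[
\int_{B_r}\tr T\le r\int_{\p B_r}|T|+Cr\|H\|\,\|\nabla u\|_{L^2(B_r)} .
\]
With $\bar e(x)=e(x)+|T(x)|+\ell^{-3}\int_{B_{4\ell}(x)}e$, we conclude that
\begin{equation}\label{derrick}
\int_{B_r}e\le Cr\int_{\p B_r}\bar e+Cr^2\|H\|^2 .
\end{equation}

We may assume that $\varrho$ is small. Let the balls grow according to $\dot r=r$. Whenever two of them meet, also initially, replace them by one ball that contains both and has the sum of their radii. This gives increasing sets $U_t\supset U$, each a disjoint union of balls of total radius $\varrho\exp t$. We continue while this total is below $\frac1{10}$. The set $U_{t+1}$ contains the $10\ell$-neighborhood of $U_t$.

Put $I(t)=\int_{U_t}e$. Sum \eqref{derrick} over the balls and integrate over the times in $(t+1,t+2)$. The spheres sweep out disjoint parts of $U_{t+2}\setminus U_{t+1}$, so
\[
I(t)\le C\big(I(t+3)-I(t)\big)+C(\varrho\exp t)^2\|H\|^2 .
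\]
Thus $I(t)\le\frac C{C+1}I(t+3)+(\varrho\exp t)^2\|H\|^2$. Iterating $\frac13\log\frac1\varrho-O(1)$ times proves the lemma.
\end{proof}

\subsection{An interior estimate}
Call a ball $B_s(y)$ \emph{heavy} if $s\ge\ell$ and $\theta(y,s)\ge\delta_0$. The constant $\delta_0$ is fixed by the next lemma.

\begin{Lemma}\label{lem:apriori}
For $\delta_0$ small the following holds. If $r\ge\ell$ and no ball $B_s(y)$ with $y\in B_r$ and $s\le r$ is heavy, then
\[
\int_{B_{r/2}}\Big(|\nabla^2u|^2+\frac{d^2}{\ve^2}\Big)\le C\int_{B_{2r}}\Big(\frac e{r^2}+|H|^2\Big).
\]
\end{Lemma}
\begin{proof}
The functions $d$ and $\ell|\nabla u|$ are $C/\ell$-Lipschitz, and $\theta(y,\ell)<\delta_0$ on $B_r$. So both are at most $\delta=C\delta_0^{1/5}$ on $B_r$. Consequently the mean of $|\nabla u|$ on any ball $B_s(y)\subset B_r$, with $s>0$, is at most $C\delta/s$. Set
\[
\zeta=(1-|x|/r)_+,\qquad X^2=\sum_i\int\CL_\ve(\zeta^2\p_iP)\cdot\zeta^2\p_iP,\qquad X_0^2=\int_{B_{2r}}\Big(\frac e{r^2}+|H|^2\Big).
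\]
Let $G$ be an integrable kernel of mean zero supported in $B_1$. By (H2), $\|\ell^{-1}G_\ve*(\zeta^2\nabla P)\|_2\le CX$. The commutator of $\ell^{-1}G_\ve*{}$ with $\zeta^2$ has norm at most $C/r$. Both $\nabla^2K_\ve*P$ and
\[
\CL_\ve P=-\ell^{-1}\int_0^1\!\!\int K(z)\,z\cdot\nabla P(\cdot+s\ell z)\,dz\,ds
\]
have the form $\ell^{-1}G_\ve*\nabla P$. Since $d\le C|u-P|$ on $B_r$, equation \eqref{static} gives
\begin{equation}\label{ap1}
\|\zeta^2\nabla^2u\|_2+\ve^{-1}\|\zeta^2d\|_2\le C(X+X_0).
\end{equation}

Now differentiate the second form of \eqref{static} in $x_i$ and test with $\zeta^4\p_iP$. The first term equals
\[
X^2-\frac1{2\ve}\iint\big(\zeta^2(x)-\zeta^2(y)\big)^2K_\ve(x-y)\,\p_iP(x)\cdot\p_iP(y)\ge X^2-CX_0^2 .
\]
For the second term, Lemma \ref{lem:bulk} gives $\p_i(u-P)\cdot\p_iP\ge-Cd|\nabla u|^2$. The right side is $-\int H\cdot\p_iK_\ve*(\zeta^4\p_iP)\le CX_0(X+X_0)$. Together with \eqref{ap1}, this yields
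\begin{equation}\label{ap2}
X\le CX_0+C\|\zeta^2|\nabla u|^2\|_2 .
\end{equation}

We close the estimate by Hedberg's pointwise interpolation. Let $\mathsf M$ be the maximal function of $\zeta^2|\nabla^2u|$. Comparing $\nabla u(y)$ with its mean on $B_{s\zeta(y)}(y)$ gives
\[
\zeta|\nabla u|\le C(\delta/s+s\mathsf M)\qquad\text{for }0<s\le r/2 .
\]
The choice $s=\min(r/2,\sqrt{\delta/\mathsf M})$ shows that $\zeta^2|\nabla u|^2\le C\delta\mathsf M+C|\nabla u|/r$ on $B_r$. By \eqref{ap1}, the last term of \eqref{ap2} is therefore at most $C\delta X+CX_0$. For small $\delta_0$ we get $X\le CX_0$, and \eqref{ap1} finishes the proof.
\end{proof}

\section{Small-energy regularity without monotonicity}

Lemma \ref{lem:apriori} needs small energy at all scales. For harmonic maps the monotonicity formula deduces this from smallness at one scale. The following theorem takes its place. We use defect measures in the spirit of Lin \cite{Lin}, but for an energy that is normalized by its own size.

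\begin{Theorem}\label{thm:reg}
There is $\theta_*\in(0,1)$ with the following property. If $B_s(x)$ is heavy, $s\le R\le\frac12$ and $R\|H\|^2\le\theta_*^2$, then $\theta(x,R)>\theta_*$.
\end{Theorem}
\begin{proof}
Suppose that the statement fails for a sequence $\theta_*=\theta_j\to0$. For the $j$-th map the violating triples $(x,s,R)$ form a compact set. Choose one with the least $R$ and rescale $B_R(x)$ to $B_1$. Put $\fm_j=\theta_j^{-1}e\,dx$. Then
\begin{equation}\label{norm}
\fm_j(B_1)\le1,\qquad\theta_j^{-1}\int_{B_1}|H_j|^2\to0,
\end{equation}
and by the minimality of $R$,
\begin{equation}\label{lower}
\fm_j(B_r(y))>r\qquad\text{if $B_s(y)$ is heavy and }s\le r<1 .
\end{equation}
From now on we consider only heavy balls contained in $B_1$. Their radii are at most $\theta_j/\delta_0$, and their centers form a compact set $S_j$ containing $0$.

\emph{Step 1: Structure of blow-up limits.} Consider any further translations and magnifications, with the lengths $\fm_j$ and the sets $S_j$ rescaled accordingly. Let $\mathcal O$ be $B_1$ or $\RR^3$. We speak of a \emph{blow-up} on $\mathcal O$ if $\dist(0,S_j)\to0$ and if, for every compact subset of $\mathcal O$,
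\begin{itemize}
\item it lies in the image of the original unit ball for large $j$;
\item its $\fm_j$-measure is bounded;
\item the radii of the heavy balls centered in it tend to zero uniformly.
\end{itemize}
In particular $\ell\to0$. Along a subsequence, $\fm_j\rightharpoonup\fm$ and $\theta_j^{-1}T\,dx\rightharpoonup\mathsf T$ as measures, and $S_j$ converges in the Kuratowski sense to a closed set $\Sigma\ni0$ of $\mathcal O$. We have $|\mathsf T|\le C\fm$, and $\dv\mathsf T=0$ by Lemma \ref{lem:stress} and \eqref{norm}. By \eqref{lower},
\begin{equation}\label{lower2}
\fm(\overline B_r(y))\ge r\qquad\text{for }y\in\Sigma,\ r<1,\ \overline B_r(y)\subset\mathcal O .
\end{equation}
Hence $\CH^1\llcorner\Sigma\le C\fm$, and $\Sigma$ is Lebesgue null.

By Poincar\'e's inequality and the bound on $d$, there are $A_j\in\CM$ such that $w_j=\theta_j^{-1/2}(P_j-A_j)$ is bounded in $H^1_{loc}$. Let $A_j\to A$ and $w_j\rightharpoonup w$. The component of $w_j$ normal to $\CM$ at $A_j$ is bounded by $C(\theta_j^{-1/2}d+\theta_j^{1/2}|w_j|^2)$, which tends to zero in $L^1_{loc}$. So $w$ takes values in $T_A\CM=\{J_bA:b\in\RR^3\}$. Dividing \eqref{rot} by $\theta_j^{1/2}$ gives $\int\BA(\nabla w,\nabla\psi)=0$ for all test functions $\psi$ with values in $T_A\CM$. This is an elliptic system with constant coefficients. Thus $w$ is smooth, and its stress
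\[
T^0_{ij}=\tfrac12\BA(\nabla w,\nabla w)\delta_{ij}-\tfrac12\int z_jK(z)(z\cdot\nabla w)\cdot\p_iw\,dz
\]
is divergence free.

Near a point outside $\Sigma$, Lemma \ref{lem:apriori} applies for large $j$. There $d^2/(\ve\theta_j)\to0$ in $L^1$, and $\theta_j^{-1/2}\nabla u_j$ and $\nabla w_j$ converge strongly in $L^2$ to $\nabla w$. An integration by parts in $z$ identifies the limit of $T'[w_j]$ as $T^0$. Therefore
\[
\fm=|\nabla w|^2dx+\fm^s,\qquad\mathsf T=T^0dx+\mathsf T^s,\qquad\dv\mathsf T^s=0,
\]
where $\fm^s$ has support $\Sigma$ and $|\mathsf T^s|\le C\fm^s$.

We claim that
\begin{equation}\label{cone}
\tr\mathsf T^s\ge c\,\fm^s .
\end{equation}
Take a small ball $B_r$ centered on $\Sigma$ with $\fm(\p B_r)=0$. Let $\tilde w$ equal $w$ on $B_r$ and be constant outside $B_{2r}$, with $\int|\nabla\tilde w|^2=O(r^3)$. Let $\zeta$ be a cut-off equal to $1$ on $B_r$ and supported in $B_{r'}$. Apply \eqref{garding} with $P'=A_j+\theta_j^{1/2}(\tilde w+\zeta(w_j-w))$ and divide by $\theta_j$. Letting $j\to\infty$ and then $r'\downarrow r$, we get $c\,\fm^s(B_r)\le\tr\mathsf T^s(B_r)+O(r^3)$. In view of \eqref{lower2}, differentiation of measures gives \eqref{cone}.

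Each row of $\mathsf T^s$ is locally a normal one-dimensional current. A normal current of dimension one that is concentrated on a set of $\sigma$-finite $\CH^1$ measure is rectifiable \cite[Section 8]{AK}. By \eqref{cone} and \eqref{lower2}, it follows that $\Sigma$ is rectifiable, with a unit tangent $\mathbf t$, and
\begin{equation}\label{rect}
\mathsf T^s=\mathbf b\otimes\mathbf t\,\CH^1\llcorner\Sigma,\qquad\fm^s=\vartheta\,\CH^1\llcorner\Sigma,\qquad\mathbf b\ne0\ \text{ and }\ \vartheta\ge\tfrac12\quad\CH^1\text{-a.e.}
\end{equation}

\emph{Step 2: The set $\Sigma$ has no free ends.} Let $\Sigma'\ni0$ be open and closed in $\Sigma$. Let $\phi$ be $|x|$ or $-x_3$, and suppose that $\Sigma'\cap\{\phi\le L\}$ is compact. We claim that
\begin{equation}\label{two}
\CH^1(\Sigma'\cap\{0<\phi<L\})\ge2L .
\end{equation}
The measure $\mathsf T^s\llcorner\Sigma'$ is divergence free. Test it with functions of $\phi$ that vanish for $\phi\ge L$. By the area formula, for a.e.\ $s\in(0,L)$ the set $\Sigma'\cap\{\phi=s\}$ is finite, $\mathbf b$ and $\mathbf t\cdot\nabla\phi$ do not vanish on it, and
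\[
\sum_{\Sigma'\cap\{\phi=s\}}\operatorname{sign}(\mathbf t\cdot\nabla\phi)\,\mathbf b=0 .
\]
So this set is not a single point. If it were empty, the restriction of $\mathsf T^s$ to $\Sigma'\cap\{\phi<s\}$ would be divergence free with compact support. Its trace would then integrate to zero, contrary to \eqref{cone}. Hence almost every level has at least two points, which proves \eqref{two}.

\emph{Step 3: A line of least density.} The original sequence is a blow-up on $B_1$. For it, \eqref{two} gives $\CH^1(\Sigma)\ge2$, while $\fm(B_1)\le1$. By \eqref{rect}, $\vartheta=\frac12$ a.e. Now magnify slowly about a point at which $\fm$ has the tangent measure $\frac12\CH^1$ on a line. A diagonal argument gives a blow-up on $\RR^3$ in which all heavy radii tend to zero and, in suitable coordinates, $\Sigma$ is the $x_3$-axis and $\fm=\frac12\CH^1\llcorner\Sigma$. We continue with this sequence.

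\emph{Step 4: Blow-up at a gap.} Let $\mathcal Z=\{x_1^2+x_2^2\le1,\ |x_3|\le1\}$, and let $\nu_j$ be the projection of $\fm_j\llcorner\mathcal Z$ to the axis. Its mass tends to $1$. The one-sided maximal inequality of F.~Riesz has constant $1$, and the two-sided one has constant $2$. Since $\frac43+\frac2{100}<\frac32$, for large $j$ there is $z_j\in[-\frac34,\frac34]$ with
\begin{equation}\label{maximal}
\nu_j((z_j-t,z_j))\le\tfrac34t\quad\text{for all }t>0,\qquad\nu_j(I)\le100|I|\quad\text{for all intervals }I\ni z_j .
\end{equation}
For large $j$, every heavy ball $B_s(y)$ with $y\in\mathcal Z$ and $|y_3|\le\frac78$ lies in $\mathcal Z$. Thus $\delta_0s/\theta_j\le100(|y_3-z_j|+2s)$, and so
\begin{equation}\label{gap}
s\le C\theta_j|y_3-z_j| .
\end{equation}
Let $y^j$ be a highest point of $S_j\cap\mathcal Z\cap\{x_3\le z_j\}$, and put $\rho_j=z_j-y^j_3$. Since $S_j$ converges to the axis, $\rho_j\to0$ and $y^j$ approaches the axis. By \eqref{gap}, $\rho_j>0$.

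Magnify by $1/\rho_j$ about $y^j$. By \eqref{maximal} and \eqref{gap}, this is a blow-up on $\RR^3$. Its limit satisfies
\[
\Sigma\cap\{0<x_3<1\}=\emptyset,\qquad\fm(\{-L<x_3<1\})\le\tfrac34(L+1)\quad\text{for all }L>0 .
\]
Thus $\Sigma'=\Sigma\cap\{x_3\le0\}$ is open and closed in $\Sigma$, and $\Sigma'\cap\{x_3\ge-L\}$ is compact by \eqref{lower2}. Now \eqref{two} and \eqref{rect} give $L\le\frac34(L+1)$, which is false for $L>3$.
\end{proof}

\begin{Corollary}\label{cor:reg}
If $2\ell\le r\le\frac12$, $r\|H\|^2\le\theta_*^2$ and $\theta(x,r)\le\theta_*/2$, then
\[
\int_{B_{r/4}(x)}|\nabla^2u|^2\le C\int_{B_r(x)}\Big(\frac e{r^2}+|H|^2\Big),\qquad\|\nabla u\|_{L^6(B_{r/4}(x))}\le Cr^{-1/2}.
\]
\end{Corollary}
\begin{proof}
For $y\in B_{r/2}(x)$ we have $\theta(y,r/2)\le\theta_*$. By Theorem \ref{thm:reg}, no ball $B_s(y)$ with $s\le r/2$ is heavy. Apply Lemma \ref{lem:apriori} and Sobolev's inequality.
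\end{proof}

\begin{Corollary}\label{cor:static}
Consider a sequence with $\ve\to0$, with $\int_\TT e+\|H\|^2$ bounded, and with $u\to Q_0$ in $L^2$. Then $Q_0\in H^2_{loc}$ outside a closed set of finite $\CH^1$ measure. For all $\varphi\in C^\infty(\TT)$ and $b\in\RR^3$,
\begin{equation}\label{staticlimit}
\int_\TT\varphi\,H\cdot J_bu\to\int_\TT\BA\big(\nabla Q_0,\nabla(\varphi J_bQ_0)\big).
\end{equation}
\end{Corollary}
\begin{proof}
It suffices to treat a subsequence with $H\rightharpoonup H_0$ and $e\,dx\rightharpoonup\fm$. For a small fixed $r_0$, let $\Sigma$ be the set of $x$ with $\fm(\overline B_r(x))\ge\theta_*r/2$ for all $r\le r_0$. It is closed and has finite $\CH^1$ measure. Outside $\Sigma$, Corollary \ref{cor:reg} bounds $u$ in $H^2_{loc}$, so $P\to Q_0$ strongly in $H^1_{loc}$. By \eqref{rot}, the right side of \eqref{staticlimit} equals $\int\varphi H_0\cdot J_bQ_0$ whenever $\varphi$ vanishes near $\Sigma$.

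A compact set of finite $\CH^1$ measure in three dimensions has zero capacity \cite[Section 4.7]{EG}. So there are smooth functions $0\le\chi\le1$, equal to $1$ near $\Sigma$, that tend to zero in $H^1$. Using $(1-\chi)\varphi$ extends the identity to all $\varphi$.
\end{proof}

\section{Global existence and uniform energy estimate}

\begin{proof}[Proof of Theorem \ref{main}\,{\rm(i)}]
Here constants may depend on $\ve$. We use propagation of compactness, as Lions and Masmoudi \cite{LM} did for the dilute rod model.

\emph{Step 1: Approximation.} Let $\varrho_j$ be the Fej\'er kernel on $\TT$, and write $\bar v=\varrho_j*v$. Replace $v$ by $\bar v$ in \eqref{DOf} and in $\sigma$, and replace \eqref{DOv} by
\[
\p_tv-\eta_s\Delta v+\nabla p=\varrho_j*\big(\dv(\sigma-\bar v\otimes\bar v)+F\big),\qquad v(0)=\varrho_j*v^{in}.
\]
Smooth $f^{in}$ by the heat flow in $(x,m)$ for time $1/j$. This does not increase the entropy, and the data converge in $L^1$. Integration by parts on $\BS$ gives
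\[
\sigma=\sigma(\kappa,f)=\eta_r\langle(m\cdot\kappa m)m\otimes m\rangle_f+\ve^{-1}\big\langle3m\otimes m-I-\nabla_m(u\cdot Y)\otimes m\big\rangle_f .
\]
The velocity lies in a finite-dimensional space, and all $x$-derivatives of $u$ are bounded a priori. For given $(v,u)$, the equation for $f$ is linear and parabolic on $\BS$ along each trajectory. The contraction principle therefore gives a smooth solution $(f_j,v_j)$ with $f_j>0$ and $\int_\BS f_j=1$. Testing with $\mu/\ve$ and $v_j$ gives \eqref{energy} with equality, where $D$ is formed from $\bar v_j$. Hence the solution is global.

Fix a bounded time interval. By the Aubin--Lions lemma and the entropy bound, a subsequence satisfies $v_j\to v$ in $L^3$, $\nabla v_j\rightharpoonup\kappa$ in $L^2$, $f_j\rightharpoonup f$ in $L^1$, $u_j\to u$ uniformly with its $x$-derivatives, and $\sigma_j\rightharpoonup\bar\sigma$ in $L^2$. The probability measures on $\BS$ form a compact subset of $H^{-2}(\BS)$. We measure them in the Hilbert norm $\|\cdot\|_*$ of $H^{-4}(\BS)$. Let $\EE$ denote averaging over the Young measure generated by $(\nabla\bar v_j,f_j)$, with variables $(A,\phi)$. Then $\EE A=\kappa$ and $\EE\phi=f$. We shall prove that $y=\EE\|\phi-f\|_*^2$ vanishes.

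\emph{Step 2: Oscillations of the velocity gradient.} By truncation, along a subsequence, $\sigma_j-\bar\sigma=\sigma_j'+\sigma_j''$, where $|\sigma'_j|^2$ is equi-integrable and $\sigma''_j\to0$ in $L^{3/2}$. Let $w_j$ solve the Stokes evolution problem with force $\dv\varrho_j*\sigma'_j$ and zero data. Then $w_j\to0$ in $L^2$, and its pressure is bounded in $L^2$. Maximal $L^p$ regularity shows that $|\nabla w_j|^2$ is equi-integrable and that $\nabla(v_j-v-w_j)\to0$ in $L^{3/2}$. Here the bounded forces $F_j$ contribute a compact term.

For a test function $\varphi\ge0$, the local energy identity of $w_j$ gives
\[
\iint\varphi\big(\eta_s|\nabla w_j|^2+(\varrho_j*\sigma_j'):\nabla w_j\big)\to0 .
\]
The commutator of $\varphi$ with $\varrho_j*{}$ tends to zero in norm. By Jensen's inequality we get $\limsup\iint\varphi(\eta_s|\nabla\bar w_j|^2+\sigma'_j:\nabla\bar w_j)\le0$. By equi-integrability this means
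\[
\eta_s\EE|A-\kappa|^2+\EE\big[(\sigma(A,\phi)-\bar\sigma):(A-\kappa)\big]\le0\quad\text{a.e.}
\]
Since $\EE(A-\kappa)=0$, we may replace $\bar\sigma$ by $\sigma(\kappa,f)$. The stress is monotone in its first argument, and $|\sigma(\kappa,\phi)-\sigma(\kappa,f)|\le C(1+|\kappa|)\|\phi-f\|_*$. Hence
\begin{equation}\label{osc}
\EE|A-\kappa|^2\le C(1+|\kappa|^2)\,y .
\end{equation}

\emph{Step 3: Propagation.} Write the kinetic equation as $(\p_t+\bar v_j\cdot\nabla)f_j=\mathcal G(\nabla\bar v_j)f_j$. The operator $\mathcal G(A)$ is $\ve^{-1}\Delta_m$ plus a first-order operator whose coefficients are smooth in $m$ and affine in $A$. Thus
\[
(\mathcal G(\kappa)\psi,\psi)_*\le C(1+|\kappa|^2)\|\psi\|_*^2,\qquad\|(\mathcal G(A)-\mathcal G(\kappa))\phi\|_*\le C|A-\kappa|
\]
for all $\psi\in H^{-2}$ and all probability measures $\phi$. Pass to the limit in the equations for $f_j$ and $\|f_j\|_*^2$, and renormalize the first one \cite{DL}. Subtraction gives $y(0)=0$ and, by \eqref{osc},
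\[
\p_ty+v\cdot\nabla y=2\,\EE\big(\mathcal G(A)\phi-\mathcal G(\kappa)f,\ \phi-f\big)_*\le C(1+|\kappa|^2)\,y .
\]
Renormalizing again, $\int_\TT\log(1+y(t)/\delta)\le C\iint(1+|\kappa|^2)$ for every $\delta>0$. So $y=0$.

All moments of $f_j$ therefore converge strongly, and we can pass to the limit in both equations. Inequality \eqref{energy} follows by weak lower semicontinuity, since the entropy and the Fisher information are convex. A diagonal argument gives a solution for all time.
\end{proof}

From now on $(f_\ve,v_\ve)$ is as in Theorem \ref{main}\,(ii), and $T$ is fixed. Constants are independent of $\ve$, and we often omit the index $\ve$. At each time, $H$ and $e$ are defined as in Section 3.

\begin{Proposition}\label{prop:bounds}
For a.e.\ $t$, and also for the initial data,
\begin{equation}\label{bounds}
\int_\TT\Big(e+\ve|\nabla^2u|^2+\tfrac1\ve|Q-u|^2+\tfrac1\ve\|f-M_Q\|_{L^1(\BS)}^2\Big)\le C .
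\end{equation}
Almost everywhere,
\begin{equation}\label{bounds2}
|H|+|\sigma|+|\p_tQ+\dv(vQ)|\le C\big(|\nabla v|+\|g\|_{L^2(\BS)}\big).
\end{equation}
Finally, $F_i=H\cdot\p_iu+\ve^{-1}\p_i\log Z(u)$.
\end{Proposition}
\begin{proof}
By (H2) and Plancherel's theorem, $\int Q\cdot\CL_\ve Q$ controls the integrals of $|\nabla u|^2$, $\ve|\nabla^2u|^2$ and $|Q-u|^2/\ve$; compare \cite[Section 5]{LW}. By \eqref{entropy} with $A=Q$, Lemma \ref{lem:bulk} and Pinsker's inequality, $\CE_0[f]-E_0$ controls $d(Q)^2+\|f-M_Q\|_{L^1}^2$. This gives \eqref{bounds}.

Next,
\begin{equation}\label{gradient}
g=\tfrac2\ve\sqrt{M_u}\,\nabla_m\sqrt{f/M_u},
\end{equation}
and $M_u$ is bounded above and below. Let $s=\int_\BS\sqrt{fM_u}\in[0,1]$. Poincar\'e's inequality for the measure $M_u\,dm$ gives
\[
\|\sqrt f-\sqrt{M_u}\|^2_{L^2(\BS)}=2(1-s)\le2(1-s^2)\le C\ve^2\|g\|^2_{L^2(\BS)} .
\]
This bounds $H=\ve^{-1}\int_\BS Y(f-M_u)$. The other two bounds follow from $\ve^{-1}f\nabla_m\mu=\sqrt f\,g$ and from testing \eqref{DOf} with $Y$. The formula for $F$ follows from $\Gamma=\nabla\log Z$.
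\end{proof}

\section{Compactness of the moments}

By Proposition \ref{prop:bounds}, $u_\ve$ is bounded in $L^\infty H^1$, $\p_tu_\ve$ in $L^2H^{-1}$, and $\p_tv_\ve$ in $L^2H^{-3}$. Along a subsequence, therefore,
\begin{equation}\label{conv}
\begin{gathered}
u_\ve\to Q_0\ \text{ in }C([0,T];L^2),\qquad f_\ve\to M_{Q_0}\ \text{ in }L^\infty L^1,\qquad v_\ve\to v\ \text{ in }L^2L^2,\\
(\nabla v_\ve,\,H_\ve,\,\sigma_\ve,\,g_\ve)\rightharpoonup(\nabla v,\,H_0,\,\sigma_0,\,g_0)\ \text{ in }L^2 .
\end{gathered}
\end{equation}
The limit satisfies $Q_0\in L^\infty(0,T;H^1(\TT;\CM))$ and $\p_tQ_0+v\cdot\nabla Q_0\in L^2L^2$. In particular $\p_tQ_0\in L^2L^{3/2}$.

\begin{Lemma}
We have $Q_0=Q_n$, where $n\in L^\infty H^1\cap C([0,T];L^2)$ is a unit field, periodic up to sign, with $\p_tn\in L^2L^{3/2}$ and $\p_tn+v\cdot\nabla n\in L^2L^2$.
\end{Lemma}
\begin{proof}
By Lemma \ref{lem:bulk}, $Q_0$ corresponds to a field $\Pi$ of rank-one projections with the same regularity. An $H^1$ line field on a simply connected domain has exactly two $H^1$ orientations \cite{BZ}. So $\Pi(t)=n\otimes n$, with $n$ periodic up to sign and hence defined on the doubled torus. There, the unit fields with a given $H^1$ bound form a compact subset of $L^2$. The map $n\mapsto n\otimes n$ is the quotient of this set by the free involution $n\mapsto-n$, so it is a covering. The path $\Pi$ therefore lifts to $n\in C([0,T];L^2)$.

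For small $s$ let $\phi=n(t+s)\cdot n(t)$. Where $\phi>-\frac12$ we have $|n(t+s)-n(t)|\le C|\Pi(t+s)-\Pi(t)|$. By continuity, $\phi\ge\frac12$ on at least half of the torus. Sobolev's inequality for the truncation of $\phi$ at $\pm\frac12$ gives
\[
|\{\phi\le-\tfrac12\}|^{2/3}\le C|\{|\phi|<\tfrac12\}|^{1/2}\le C\|\Pi(t+s)-\Pi(t)\|_{L^{3/2}}^{3/4}.
\]
So $\{\phi\le-\frac12\}$ has space-time measure $O(s^{9/8})$ and does not contribute to the limit of the difference quotients. Hence $\p_tn\in L^2L^{3/2}$, and the chain rule gives the last claim.
\end{proof}

\section{Convergence of the elastic force via the dissipation control}

\begin{Proposition}\label{prop:force}
For every divergence-free $\varphi\in C_c^\infty(\TT\times(0,T);\RR^3)$,
\[
\iint H_\ve\cdot(\varphi\cdot\nabla)u_\ve\to\iint H_0\cdot(\varphi\cdot\nabla)Q_0 .
\]
\end{Proposition}

\subsection{Localization of a frequency band}
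Fix $\Lambda\ge1$. Let $\mathcal D(t)=\|v(t)\|_{H^1}^2+\|g(t)\|_{L^2}^2$ on $(0,T)$, extended by zero. Call $t\in(0,T)$ \emph{good} if \eqref{bounds} and \eqref{bounds2} hold at $t$, and if $\mathcal D(t)$ and the mean of $\mathcal D$ on every interval containing $t$ are at most $\Lambda$. The remaining times have measure $O(1/\Lambda)$, uniformly in $\ve$.

In Lemmas \ref{lem:band} and \ref{lem:test}, constants and the meaning of ``$j$ large'' may depend on $\Lambda$ and $\varphi$, but not on $\ve$. Fix an integer $q\ge4/\beta$, with $\beta$ from Lemma \ref{lem:balls}, and set
\[
p=18q+6,\qquad\lambda_j=2^{j^p},\qquad\tau_j=\lambda_j^{-1.55}.
\]
Note that $\lambda_{j+1}=\lambda_j^{1+o(1)}$. Let $u^j$ be the standard mollification of $u$ in $x$ at scale $1/\lambda_j$, and let $U_j=\nabla(u^{j+1}-u^j)$.

\begin{Lemma}\label{lem:band}
For $j$ large and every interval $I$ of length $2\tau_j$, there is a closed set $E\subset\TT$ such that:
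\begin{itemize}
\item[(a)] $\|U_j(t)\|_{L^2(\TT\setminus E)}\le Cj^{-2}$ for every good $t\in I$;
\item[(b)] if $\lambda_j^{-0.965}\le s\le r\le\lambda_j^{-0.96}$, then $E$ is covered by $C/s$ balls of radius $s$, and its part in any ball of radius $r$ is covered by $Cj^qr/s$ such balls.
\end{itemize}
\end{Lemma}
\begin{proof}
Write $\lambda=\lambda_j$. If $\ell\ge\lambda^{-0.999}$, then \eqref{bounds} gives $\|U_j\|_2\le C/(\lambda\ell)\le C\lambda^{-0.001}$, and we take $E=\emptyset$. We do the same if $I$ contains no good time. In the remaining case, all radii used below are much larger than $\ell$ and $1/\lambda$.

First we show that at every good time
\begin{equation}\label{trunc}
\big\|\min(|U_j|,\lambda^{0.99})\big\|_2^2\le C\lambda^{-0.01}.
\end{equation}
Let $R=\lambda^{-0.995}$, and cover $\TT$ by balls $B_{R/8}(x_a)$ such that the balls $B_R(x_a)$ have bounded overlap. At most $C/R$ of them have $\theta(x_a,R)>\theta_*/2$. These contribute at most $CR^2\lambda^{1.98}$. On each of the others, $\int_{B_{R/8}}|U_j|^2\le C\lambda^{-2}\int_{B_{R/4}}|\nabla^2u|^2$. By Corollary \ref{cor:reg}, their total contribution is at most $C\lambda^{-2}R^{-2}$. This proves \eqref{trunc}.

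Next, \eqref{bounds2} and the embedding $H^1\subset L^6$ give $\|\p_tU_j\|_\infty\le C\lambda_{j+1}^{5/2}\mathcal D^{1/2}$. For good $t,t'\in I$ it follows that $|U_j(t)-U_j(t')|\le\lambda^{0.95+o(1)}\le\lambda^{0.99}$. Applying \eqref{trunc} at both times, we get
\[
\|U_j(t)-U_j(t')\|_2^2\le C\lambda^{-0.01}.
\]
It is therefore enough to obtain (a) at one good time, which we now fix. Define
\[
O=\{x:\theta(x,r)>j^q\text{ for some }r\in[\lambda^{-0.97},\tfrac12]\},\qquad E=\{|U_j|\ge\lambda^{0.99}\}\setminus O .
\]
By Vitali's lemma, the $1/\lambda$-neighborhood of $O$ is covered by finitely many balls of radii at least $\lambda^{-0.97}$ and total radius at most $Cj^{-q}$. By Lemma \ref{lem:balls}, $\int_O|U_j|^2\le Cj^{-q\beta}\le Cj^{-4}$. Together with \eqref{trunc}, this gives (a).

Let $x\in E$ and let $s$ be as in (b). If $\theta(x,s/2)\le\theta_*/2$, the $L^6$ bound of Corollary \ref{cor:reg} would give $|U_j(x)|\le C\lambda_{j+1}^{1/2}s^{-1/2}<\lambda^{0.99}$. Hence $\int_{B_{s/2}(x)}e\ge cs$. The total energy is bounded, and $\int_{B_{3r}(x)}e\le3j^qr$ because $x\notin O$. Counting $s$-separated points of $E$ gives (b).
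\end{proof}

\subsection{Solenoidal cut-offs}
The next lemma is a smooth version of the Federer--Fleming projection \cite{FF}.

\begin{Lemma}\label{lem:FF}
There are absolute constants $c_0,C$ with the following property. Let $A\ge1$, $\delta=c_0A^{-3}$ and $1/r\in\mathbb N$. Suppose that, for $\delta r\le s\le r$, the part of $E\subset\TT$ in any ball of radius $r$ is covered by $Ar/s$ balls of radius $s$. Then there is a smooth map $\chi$, with $\chi-\mathrm{id}$ periodic, such that
\begin{gather*}
\chi=\mathrm{id}\ \text{ where }\dist(\cdot,E)\ge\delta r,\qquad\operatorname{rank}\nabla\chi\le1\ \text{ where }\dist(\cdot,E)\le\delta r/2,\\
|\chi-\mathrm{id}|\le Cr,\qquad|\nabla\chi|\le C\delta^{-1},\qquad|\nabla^2\chi|\le C\delta^{-2}r^{-1}.
\end{gather*}
\end{Lemma}
\begin{proof}
Rescale to $r=1$ and use the unit cubical grid, making all choices periodic. Let $\delta_1=c_1A^{-1/2}$ and $\delta_2=c_2\delta_1^2/A$, with $c_1,c_2$ small.

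The $\delta_1$-neighborhood of $E$ has volume at most $CA\delta_1^2$ in each cube. So the concentric cube of half the size contains a point at distance at least $\delta_1$ from $E$. Let $\pi_1$ project each cube radially from this point to its boundary. It is $C/\delta_1$-Lipschitz on each ball $B_{\delta_1/2}(x)$ with $x\in E$.

The $\delta_2$-neighborhood of $\pi_1(E)$ therefore has area at most $C(A/\delta_2)(\delta_2/\delta_1)^2=Cc_2$ in each face. Choose a point outside it in the concentric square of half the size. Let $\pi_2$ project each face radially from this point to its edges.

For $c_0$ small, $\pi=\pi_2\circ\pi_1$ is defined on the $2\delta$-neighborhood of $E$. It takes values in the edges, and $|\pi-\mathrm{id}|\le2$, $|\nabla\pi|\le C/(\delta_1\delta_2)$. Its mollification $\tilde\pi$ at scale $\delta/2$ is within $\frac18$ of $\pi$. Let $\omega:\RR\to\RR$ be smooth, with $\omega(t+1)=\omega(t)+1$ and $\omega=0$ on $[-\frac14,\frac14]$, and apply it to each coordinate. A point of an edge has two integer coordinates, so $\omega\circ\tilde\pi$ has rank at most one. Put $\chi=\mathrm{id}+\zeta(\omega\circ\tilde\pi-\mathrm{id})$, where $\zeta$ is a standard cut-off between the $\delta/2$- and $\delta$-neighborhoods of $E$.
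\end{proof}

For a divergence-free field $\Psi$ set $\chi^*\Psi=\operatorname{adj}(\nabla\chi)\,\Psi\circ\chi$. This is the pull-back of a closed two-form, so it is divergence free. It vanishes where $\nabla\chi$ has rank at most one.

\begin{Lemma}\label{lem:test}
For $j_0$ large and every $\ve$, there is a divergence-free field $\tilde\varphi\in C_c^\infty(\TT\times(0,T);\RR^3)$ with $\|\tilde\varphi\|_\infty\le2\|\varphi\|_\infty$ and
\begin{gather}
\sup_t\big(\|\tilde\varphi-\varphi\|_{H^1}+\|\p_t(\tilde\varphi-\varphi)\|_{L^{6/5}}\big)\le C/j_0,\label{test1}\\
\|(\tilde\varphi\cdot\nabla)(u-u^{j_0})(t)\|_{L^2}\le C/j_0\quad\text{at good times}.\label{test2}
\end{gather}
\end{Lemma}
\begin{proof}
\emph{Step 1: One band and one time interval.} Let $E$ be given by Lemma \ref{lem:band}. Put $r_j=2^{-\lceil0.96j^p\rceil}$ and $L=j^{p-2}$. For $j$ large, Lemma \ref{lem:FF} applies with $A=Cj^q$ at each of the scales $r=2^{-l}r_j$, $1\le l\le L$. Call the resulting maps $\chi_l$ and define
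\[
\CC\Psi=\frac1L\sum_{l=1}^L\chi_l^*\Psi .
\]
This field is divergence free. It vanishes within distance $s_j=\delta2^{-L-1}r_j$ of $E$, and it equals $\Psi$ at distance more than $r_j$ from $E$. Its value at $x$ depends only on the values of $\Psi$ in $B_{Cr_j}(x)$.

The layers $\{\delta r/2<\dist(\cdot,E)<\delta r\}$ belonging to the $L$ scales are disjoint, and each has volume at most $Cr^2$. Outside its own layer, $\chi_l^*\Psi$ is $\Psi$ or $0$. In that layer,
\[
|\chi_l^*\Psi|\le C\delta^{-2}\|\Psi\|_\infty,\qquad|\nabla\chi_l^*\Psi|\le C\delta^{-3}\big(r^{-1}\|\Psi\|_\infty+\|\nabla\Psi\|_\infty\big).
\]
Since $\delta^{-3}=Cj^{9q}$ and $L^{1/2}=j^{9q+2}$, we obtain
\begin{equation}\label{Cbounds}
\begin{aligned}
\|\CC\Psi\|_\infty&\le(1+Cj^{-2})\|\Psi\|_\infty,\\
\|\nabla\CC\Psi\|_\infty&\le Cj^{9q}\big(2^Lr_j^{-1}\|\Psi\|_\infty+\|\nabla\Psi\|_\infty\big),\\
\|\CC\Psi-\Psi\|_{H^1}&\le Cj^{-2}\|\Psi\|_\infty+Cj^{9q}r_j\|\nabla\Psi\|_\infty,\\
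\|\CC\Psi-\Psi\|_{L^{6/5}}&\le Cr_j^{5/3}\|\Psi\|_\infty .
\end{aligned}
\end{equation}

\emph{Step 2: Iteration.} Let $\{\zeta_{j,i}(t)\}_i$ be a smooth partition of unity subordinate to the intervals $((i-1)\tau_j,(i+1)\tau_j)$, with $|\zeta_{j,i}'|\le C/\tau_j$. Let $E_{j,i}$ and $\CC_{j,i}$ be the corresponding sets and operators. Define
\[
\Psi_{j_0}=\varphi,\qquad\Psi_{j+1}(t)=\sum_i\zeta_{j,i}(t)\,\CC_{j,i}\Psi_j(t).
\]
Once $\lambda_j^{-0.999}\le\ell$, the sets are empty and the sequence is constant. Let $\tilde\varphi$ be its final value.

We have $r_j/r_{j+1}\ge2^{j^{p-1}}$. So for $j_0$ large, induction with \eqref{Cbounds} gives
\[
\|\Psi_j\|_\infty\le2\|\varphi\|_\infty,\qquad\|\nabla\Psi_j\|_\infty\le2^{-j}r_j^{-1},\qquad\|\p_t\Psi_j\|_\infty\le\tau_j^{-1}.
\]
Since $\Psi_{j+1}-\Psi_j=\sum_i\zeta_{j,i}(\CC_{j,i}\Psi_j-\Psi_j)$, it follows that
\[
\|\Psi_{j+1}-\Psi_j\|_{H^1}\le Cj^{-2},\qquad\|\p_t(\Psi_{j+1}-\Psi_j)\|_{L^{6/5}}\le Cr_j^{5/3}\tau_j^{-1}\le C\lambda_j^{-0.05}.
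\]
Summing over $j\ge j_0$ gives \eqref{test1}.

Let $x$ belong to $E_{j,i}$ for each of the at most two indices $i$ with $\zeta_{j,i}(t)\ne0$. Then $\Psi_{j+1}(t)=0$ on $B_{s_j}(x)$. The later steps have total range of dependence $C\sum_{j'>j}r_{j'}<s_j$, so $\tilde\varphi(x,t)=0$. By Lemma \ref{lem:band}\,(a), $\||\tilde\varphi|\,U_j(t)\|_2\le Cj^{-2}$ at good times. Summing over $j\ge j_0$ gives \eqref{test2}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:force}]
Decompose
\begin{align*}
(\varphi\cdot\nabla)(u-Q_0)={}&((\varphi-\tilde\varphi)\cdot\nabla)u+(\tilde\varphi\cdot\nabla)(u-u^{j_0})\\
&+(\tilde\varphi\cdot\nabla)(u^{j_0}-Q_0)+((\tilde\varphi-\varphi)\cdot\nabla)Q_0 .
\end{align*}
Let $I_1,\dots,I_4$ be the integrals of these terms against $H_\ve$. For $I_1$ we use the momentum equation, tested with $\psi=\varphi-\tilde\varphi$:
\[
I_1=\iint\big(-v_\ve\cdot\p_t\psi+(\eta_s\nabla v_\ve+\sigma_\ve-v_\ve\otimes v_\ve):\nabla\psi\big).
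\]
Since $v_\ve$ is bounded in $L^2H^1$ and $\sigma_\ve$ in $L^2L^2$, \eqref{test1} gives $|I_1|\le C_\Lambda/j_0$.

In $I_2$ the good times contribute at most $C_\Lambda/j_0$, by \eqref{test2}. The other times contribute at most $C\Lambda^{-1/2}$, with $C$ independent of $\Lambda$. Indeed, they have measure $O(1/\Lambda)$, and $\|\tilde\varphi\|_\infty\le2\|\varphi\|_\infty$.

As $\ve\to0$, $\nabla u^{j_0}$ converges strongly in $L^2$ to the mollification of $\nabla Q_0$. Hence $\limsup_\ve|I_3|\to0$ as $j_0\to\infty$. Finally, $\tilde\varphi-\varphi$ is bounded and, by \eqref{test1}, small in measure, while $|\nabla Q_0|^2$ is a fixed integrable function. Hence $\sup_\ve|I_4|\to0$ as $j_0\to\infty$.

Letting $\ve\to0$, then $j_0\to\infty$, then $\Lambda\to\infty$, we obtain $\iint H_\ve\cdot(\varphi\cdot\nabla)(u_\ve-Q_0)\to0$. The weak convergence of $H_\ve$ completes the proof.
\end{proof}

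\section{Completing the proof of Theorem \ref{main}}

\emph{Step 1: The molecular field.} Define $h\in L^2L^2$, with $h\cdot n=0$, by
\begin{equation}\label{defh}
h\cdot(b\wedge n)=-H_0\cdot J_bQ_n\qquad\text{for all }b\in\RR^3 .
\end{equation}
This is consistent because $J_bQ_n$ is the derivative of $n\mapsto Q_n$ in the direction $b\wedge n$. For the same reason,
\begin{equation}\label{forceid}
H_0\cdot\p_iQ_0=-h\cdot\p_in .
\end{equation}
Let $\Phi_\ve(t)$ be the difference of the two sides of \eqref{staticlimit} at time $t$. It is bounded in $L^2(0,T)$. By Corollary \ref{cor:static}, for each $\Lambda$ the product of $\Phi_\ve$ with the indicator of $\{\|H_\ve(t)\|\le\Lambda\}$ tends to zero a.e. Hence $\Phi_\ve\to0$ in $L^1(0,T)$, and for a.e.\ $t$
\[
\int_\TT\varphi\,H_0\cdot J_bQ_0=\int_\TT\BA\big(\nabla Q_0,\nabla(\varphi J_bQ_0)\big).
\]
The right side is the first variation of $\int E_{OF}$ in the direction $\varphi\,b\wedge n$. This proves \eqref{weakh}. By Fatou's lemma, $\liminf\|H_\ve(t)\|<\infty$ for a.e.\ $t$, so Corollary \ref{cor:static} also provides the sets $\Sigma_t$.

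\emph{Step 2: The flux on the sphere.} We now carry out the computation of \cite{KD,EZ} for weak limits. Write $\langle\cdot\rangle=\langle\cdot\rangle_{f_n}$ and $w=g_0/\sqrt{f_n}$. Let $\mathsf P$ be the orthogonal projection of $L^2(f_n\,dm;T\BS)$ onto gradients. By \eqref{gradient}, $w$ is a weak limit of gradients in $m$, so $\mathsf Pw=w$. By \eqref{conv}, $\sqrt{f_\ve}\to\sqrt{f_n}$ in $L^2$, and the moments of $f_\ve$ are bounded and converge strongly. We may therefore pass to the limit in \eqref{DOf} and in the stress:
\begin{gather*}
\p_tf_n+v\cdot\nabla f_n+\dv_m\big(f_n(\kappa m)^\top\big)=\dv_m(f_nw),\\
\sigma_0=\eta_r\langle(m\cdot Dm)\,m\otimes m\rangle+\langle w\otimes m\rangle .
\end{gather*}
For $b\perp n$ let $X_b=(n\wedge b)\wedge m=(n\cdot m)b-(b\cdot m)n$. With $\dot n=\p_tn+v\cdot\nabla n$, the chain rule gives $(\p_t+v\cdot\nabla)f_n=-\dv_m(f_nX_{\dot n})$. The field $\Omega m-X_{\Omega n}$ is a rotation about $n$. It preserves $f_n$, so $\mathsf P$ annihilates it. Since $(Dm)^\top$ is a gradient, we conclude that
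\begin{equation}\label{w}
w=(Dm)^\top-\mathsf PX_N .
\end{equation}

\emph{Step 3: The Leslie stress.} Let $b,b'\perp n$, and let $D'$ be symmetric and traceless. Axial symmetry gives $\langle m\otimes m\rangle=S_2\,n\otimes n+\frac13(1-S_2)I$ and
\begin{gather*}
\langle\mathsf PX_b\cdot\mathsf PX_{b'}\rangle=\gamma_1\,b\cdot b',\qquad\langle X_b\cdot D'm\rangle=S_2\,b\cdot D'n,\\
\begin{split}
\langle(m\cdot Dm)(m\cdot D'm)\rangle={}&S_4(n\cdot Dn)(n\cdot D'n)+\tfrac47(S_2-S_4)\,Dn\cdot D'n\\
&+2\big(\tfrac1{15}-\tfrac2{21}S_2+\tfrac1{35}S_4\big)D:D' .
\end{split}
\end{gather*}
Here $\gamma_1>0$, since $f_n$ is not invariant under rotations about an axis orthogonal to $n$. For antisymmetric $\Omega'$, formula \eqref{w} now gives
\begin{equation}\label{stress}
\begin{split}
\sigma_0:(D'+\Omega')={}&(\eta_r-1)\langle(m\cdot Dm)(m\cdot D'm)\rangle+\langle Dm\cdot D'm\rangle\\
&+\gamma_2N\cdot D'n-(\gamma_1N+\gamma_2Dn)\cdot\Omega'n .
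\end{split}
\end{equation}
By \eqref{Leslie}, the right side is $\sigma^L:(D'+\Omega')$. Thus $\sigma_0-\sigma^L$ is a multiple of the identity.

Together with \eqref{conv}, Proposition \ref{prop:force} and \eqref{forceid}, this proves \eqref{ELv}. The force $H_\ve\cdot\nabla u_\ve$ is bounded in $L^2L^1$, so Proposition \ref{prop:force} extends to test fields that do not vanish at $t=0$. This gives the initial condition for $v$. The one for $n$ follows from \eqref{bounds} and \eqref{conv}.

\emph{Step 4: The director equation.} Let $\Omega'm=b\wedge m$. This field is divergence free on $\BS$. Using $\Gamma(u)\cdot J_bu=0$, we find
\[
\sigma_\ve:\Omega'=\tfrac1\ve\langle\nabla_m\mu\cdot\Omega'm\rangle_{f_\ve}=-\tfrac1\ve\,u_\ve\cdot J_bQ_\ve=H_\ve\cdot J_bu_\ve .
\]
In the limit, \eqref{defh} gives $\sigma_0:\Omega'=-h\cdot\Omega'n$. Comparison with \eqref{stress} yields \eqref{ELn}.

\emph{Step 5: The energy inequality.} For a.e.\ $t$, Fatou's lemma for Fourier series gives $\liminf\frac12\int Q_\ve\cdot\CL_\ve Q_\ve\ge\int E_{OF}$. The dissipation in \eqref{energy} is weakly lower semicontinuous. Its limit is bounded below by the integral of
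\[
\eta_s|\nabla v|^2+\eta_r\langle(m\cdot Dm)^2\rangle+\langle|w|^2\rangle .
\]
By \eqref{w} and the identities of Step 3, this is the dissipation in \eqref{ELenergy}. A diagonal argument in $T$ completes the proof.\qed

\begin{thebibliography}{99}
\bibitem{AK} L. Ambrosio and B. Kirchheim, \emph{Currents in metric spaces}, Acta Math. 185 (2000).
\bibitem{BZ} J. M. Ball and A. Zarnescu, \emph{Orientability and energy minimization in liquid crystal models}, Arch. Ration. Mech. Anal. 202 (2011).
\bibitem{CT} G. Canevari and J. M. Taylor, \emph{H\"older regularity and convergence for a non-local model of nematic liquid crystals in the large-domain limit}, arXiv:2101.10288.
\bibitem{CL} A. Contreras and X. Lamy, \emph{Singular perturbation of manifold-valued maps with anisotropic energy}, Anal. PDE 15 (2022).
\bibitem{DLL} W. Ding, J. Li and W. Li, \emph{Nonstationary weak limit of a stationary harmonic map sequence}, Comm. Pure Appl. Math. 56 (2003).
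\bibitem{DL} R. J. DiPerna and P.-L. Lions, \emph{Ordinary differential equations, transport theory and Sobolev spaces}, Invent. Math. 98 (1989).
\bibitem{DE} M. Doi and S. F. Edwards, \emph{The Theory of Polymer Dynamics}, Oxford University Press, 1986.
\bibitem{EZ} W. E and P. Zhang, \emph{A molecular kinetic theory of inhomogeneous liquid crystal flow and the small Deborah number limit}, Methods Appl. Anal. 13 (2006).
\bibitem{EL} E. Emmrich and R. Lasarzik, \emph{Existence of weak solutions to the Ericksen--Leslie model for a general class of free energies}, arXiv:1711.10277.
\bibitem{EG} L. C. Evans and R. F. Gariepy, \emph{Measure Theory and Fine Properties of Functions}, CRC Press, 1992.
\bibitem{FS} I. Fatkullin and V. Slastikov, \emph{Critical points of the Onsager functional on a sphere}, Nonlinearity 18 (2005).
\bibitem{FF} H. Federer and W. H. Fleming, \emph{Normal and integral currents}, Ann. of Math. 72 (1960).
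\bibitem{HPS} R. M. H\"ofer, C. Prange and F. Sueur, \emph{Motion of several slender rigid filaments in a Stokes flow}, arXiv:2106.03447.
\bibitem{J} R. L. Jerrard, \emph{Lower bounds for generalized Ginzburg--Landau functionals}, SIAM J. Math. Anal. 30 (1999).
\bibitem{K} J. Kortum, \emph{Concentration-cancellation in the Ericksen--Leslie model}, arXiv:1912.10429.
\bibitem{KW} J. Kortum and C. Wang, \emph{Existence and compactness of global weak solutions of three-dimensional axisymmetric Ericksen--Leslie system}, arXiv:2403.18559.
\bibitem{KD} N. Kuzuu and M. Doi, \emph{Constitutive equation for nematic liquid crystals under weak velocity gradient derived from a molecular kinetic equation}, J. Phys. Soc. Japan 52 (1983).
\bibitem{Lac} C. Lacave, \emph{3D viscous incompressible fluid around one thin obstacle}, arXiv:1112.4147.
\bibitem{Las} R. Lasarzik, \emph{Dissipative solution to the Ericksen--Leslie system equipped with the Oseen--Frank energy}, arXiv:2001.02131.
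\bibitem{Lin} F.-H. Lin, \emph{Gradient estimates and blow-up analysis for stationary harmonic maps}, Ann. of Math. 149 (1999).
\bibitem{LinW} F.-H. Lin and C. Wang, \emph{Global existence of weak solutions of the nematic liquid crystal flow in dimension three}, Comm. Pure Appl. Math. 69 (2016).
\bibitem{LM} P.-L. Lions and N. Masmoudi, \emph{Global existence of weak solutions to some micro-macro models}, C. R. Math. Acad. Sci. Paris 345 (2007).
\bibitem{LZZ} H. Liu, H. Zhang and P. Zhang, \emph{Axial symmetry and classification of stationary solutions of Doi--Onsager equation on the sphere with Maier--Saupe potential}, Commun. Math. Sci. 3 (2005).
\bibitem{LW} Y. Liu and W. Wang, \emph{The small Deborah number limit of the Doi--Onsager equation without hydrodynamics}, arXiv:1707.05962.
\bibitem{S} E. Sandier, \emph{Lower bounds for the energy of unit vector fields and applications}, J. Funct. Anal. 152 (1998).
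\bibitem{T} J. M. Taylor, \emph{Oseen--Frank-type theories of ordered media as the $\Gamma$-limit of a non-local mean-field free energy}, Math. Models Methods Appl. Sci. 28 (2018).
\bibitem{V} E. G. Virga, \emph{Variational Theories for Liquid Crystals}, Chapman \& Hall, 1994.
\bibitem{WZZ} W. Wang, P. Zhang and Z. Zhang, \emph{The small Deborah number limit of the Doi--Onsager equation to the Ericksen--Leslie equation}, Comm. Pure Appl. Math. 68 (2015).
\bibitem{XZ} Z. Xin and X. Zhang, \emph{From the Landau--de Gennes theory to the Ericksen--Leslie theory in dimension two}, arXiv:2105.10652.
\end{thebibliography}

\end{document}
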